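\documentclass[a4paper,12pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\P}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\h}{\mathfrak h}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\sgn}{\mathrm{sgn}}

\title[Elliptic surfaces and zero-cycles]{On elliptic surfaces and zero-cycles for the hyper-K\"ahler fourfolds of Debarre and Voisin}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hyper-K\"ahler varieties; Elliptic surfaces; Chow motives; Zero-cycles; Finite-dimensionality}

\begin{document}

\begin{abstract}
We prove that the Chow motive of every smooth Debarre--Voisin fourfold is a direct summand of a sum of Tate twists of motives of products of two elliptic surfaces. We deduce that all sufficiently long alternating products of zero-cycles on these fourfolds vanish, as predicted by the finite-dimensionality conjecture of Kimura and O'Sullivan.
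\end{abstract}

\maketitle

\section*{Introduction}

A hyper-K\"ahler manifold is a simply connected compact K\"ahler manifold whose holomorphic $2$-forms are the multiples of one symplectic form. In dimension two these are the K3 surfaces. A projective K3 surface is covered by curves of genus one \cite{MM}, so its Chow motive is a direct summand of the motive of an elliptic surface. This covering is also the main tool in the decomposition of the small diagonal by Beauville and Voisin \cite{BV}.

Debarre and Voisin \cite{DV} attach a hyper-K\"ahler fourfold $F$ to a hyperplane section $X$ of $Gr(3,10)$. For very general $X$ the transcendental lattice of $F$ has rank $22$, so it does not come from a K3 surface. The following works are the closest to ours.

\begin{enumerate}
\item Bazhov \cite{Ba} constructed a Lagrangian variety of triangles in $F^3$. He also found a quadratic relation for the incidence correspondence in $F\times F$, modelled on Voisin's relation for lines on a cubic fourfold \cite{V08}.
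\item Voisin \cite{V18} used triangle varieties to write the symplectic form, on a generically finite cover, as a sum of forms coming from surfaces. This applies to most of the explicit families. The surfaces are not required to be of any special type.
\item Akazawa \cite{Ak} proved the Beauville--Voisin conjecture for very general $F$. That conjecture concerns the subring generated by divisors and Chern classes.
\item Nesterov and Oberdieck \cite{NO} studied elliptic curves on hyper-K\"ahler fourfolds, in particular on the variety of lines of a cubic.
\end{enumerate}

We show that elliptic surfaces control the whole Chow motive of $F$, and we use this to obtain a relation which holds for all zero-cycles. Chow groups are taken with rational coefficients.

\begin{theoremA}
(Theorem \ref{th_main})
Assume that $X$ is smooth and that $F$ is a smooth fourfold.
\begin{enumerate}
\item There are elliptic surfaces $\Sigma_1,\ldots,\Sigma_r$ such that the Chow motive of $F$ is a direct summand of a sum of Tate twists of the motives of the products $\Sigma_i\times\Sigma_j$.
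\item There is an integer $N$, independent of $F$, such that for all $z_1,\ldots,z_N\in\CH_0(F)$
$$
\sum_{\tau\in\mathfrak S_N}\sgn(\tau)\,z_{\tau(1)}\times\ldots\times z_{\tau(N)}=0\quad\mbox{in }\CH_0(F^N).
$$
\end{enumerate}
\end{theoremA}

The group $\CH_0(F)$ is infinite-dimensional in the sense of Mumford. The conjecture of Kimura and O'Sullivan \cite{Ki} nevertheless predicts that some exterior power of the motive of $F$ is zero. Item (2) is what this prediction says about zero-cycles. We do not prove the full conjecture for $F$, although item (1) reduces it to the case of elliptic surfaces. We also do not determine the smallest possible $N$.

The proof has three steps. First, we deform curves on the Hilbert square of a quartic surface to a one-parameter family of elliptic curves on $F$, which sweeps out a surface that is not Lagrangian. The description of curves on a Hilbert square by double covers is classical (see \cite{FKP}), and the dimension count is the one used for rational curves in \cite{Ra,CMP}.

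Second, we show that this surface carries the non-Tate part of the motive of $X$, and that the motive of $X$ generates that of $F$. Here we use Voisin's method of working on the universal family \cite{V13,FLV} and a flag construction of the kind studied in \cite{BFM}. For cubics, the passage from the hypersurface to the variety of lines is due to Laterveer \cite{La}.

Third, we prove the vanishing of long alternating products in the Albanese kernel of an elliptic surface. This is a weak form of a conjecture of Voisin \cite{V96}. Our argument combines the Yang--Baxter map of a pencil of conics \cite{ABS} with Roitman's method of finding lines by counting equations \cite{Ro}.

\section{The construction and the main statements}

\subsection{Construction}

Let $V_{10}$ be a complex vector space of dimension $10$ and let $\alpha\in\Lambda^3V_{10}^*$. We put
$$
X=\{V_3:\alpha|_{V_3}=0\}\subset Gr(3,V_{10}),\qquad
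F=\{W:\alpha|_{W}=0\}\subset Gr(6,V_{10}).
$$
We call $\alpha$ \emph{smooth} if $X$ is smooth of dimension $20$ and $F$ is smooth of dimension $4$. The pairs $V_3\subset W$ with $[W]\in F$ form a variety $U$ of dimension $13$:
$$
\xymatrix{
U \ar[d]^{p} \ar[r]^{q} &X\\
F&}
$$
We regard $U$ as a correspondence from $F$ to $X$ and denote its transpose by $U^t$.

\begin{theorem}[\cite{DV}]
\label{th_DV}
A general $\alpha$ is smooth and has the following properties.
\begin{enumerate}
\item $F$ is a hyper-K\"ahler fourfold of $K3^{[2]}$-type. The Pl\"ucker polarization has square $22$ and divisibility $2$, and these polarized fourfolds form a locally complete family.
\item $X$ has no odd cohomology. Its only nonzero Hodge numbers $h^{i,j}$ with $i\neq j$ are $h^{11,9}=h^{9,11}=1$.
\item The map $p_*q^*:H^{11,9}(X)\to H^{2,0}(F)$ is an isomorphism.
\end{enumerate}
\end{theorem}

Let $\mathcal M$ be the moduli space of polarized fourfolds of $K3^{[2]}$-type with these invariants. It is irreducible (see \cite{De}), so the construction dominates it.

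An \emph{elliptic surface} is a smooth connected projective surface with a morphism to a curve whose general fiber has genus one. We write $\h(Y)$ for the Chow motive of $Y$. A self-correspondence of $F$ \emph{factors through $Y$} if it is a finite sum of compositions $\Gamma'\circ\Gamma$ with $\Gamma\in\CH(F\times Y)$ and $\Gamma'\in\CH(Y\times F)$. The diagonal $\Delta_F$ factors through $Y$ exactly when $\h(F)$ is a direct summand of a sum of Tate twists of $\h(Y)$.

For $z_1,\ldots,z_N\in\CH(Y)$ we put
$$
z_1\wedge\ldots\wedge z_N=\sum_{\tau\in\mathfrak S_N}\sgn(\tau)\,z_{\tau(1)}\times\ldots\times z_{\tau(N)}\in\CH(Y^N).
$$
A subspace $G\subset\CH(Y)$ is \emph{$\wedge$-finite} if there is an $N$ such that this product vanishes for all $z_1,\ldots,z_N\in G$.

\subsection{Main statements}

In the three theorems below $\alpha$ is any smooth form. The first one decomposes the diagonal of $X$.

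\begin{theorem}
\label{th_X}
There are elliptic surfaces $\Sigma_i$, morphisms $f_i:\Sigma_i\to F$ and rational numbers $m_i$ such that
$$
\Delta_X=\sum_{i=1}^r m_i\,U\circ f_{i*}\circ f_i^*\circ U^t+\Gamma_0\quad\mbox{in }\CH_{20}(X\times X),
$$
where $\Gamma_0$ is the restriction of a cycle on $Gr(3,V_{10})^2$.
\end{theorem}

Let $I=U^t\circ U\in\CH^2(F\times F)$ be the incidence correspondence. The quadratic relation of \cite{Ba} involves the locus of pairs $(W,W')$ with $\dim(W\cap W')=4$. The second theorem removes this term and shows that the diagonal does occur.

\begin{theorem}
\label{th_quadratic}
There is a relation
$$
I^2=a\Delta_F+\Gamma_1\quad\mbox{in }\CH^4(F\times F),
$$
where $a\neq0$ and $\Gamma_1$ factors through $X$.
\end{theorem}

\begin{theorem}
\label{th_main}
\begin{enumerate}
\item \label{main_1} The motive $\h(X)$ is a direct summand of a sum of Tate twists of the $\h(\Sigma_i)$. The motive $\h(F)$ is a direct summand of a sum of Tate twists of the $\h(\Sigma_i\times\Sigma_j)$.
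\item \label{main_2} The spaces $\CH(X)$ and $\CH_0(F)$ are $\wedge$-finite. For $\CH_0(F)$ the integer $N$ can be chosen independently of $\alpha$.
\end{enumerate}
\end{theorem}

\section{Proofs of the main results}

We first deduce the theorems from the technical results of the three subsections below.

Fix a basis of $V_{10}$. We call $\alpha$ \emph{generic} if its coordinates are algebraically independent over $\Q$. They then generate a field $K$, and we write $X_K$ and $F_K$ for the varieties over $K$. Every smooth form is the value at $t=0$ of a generic form with coefficients in $\C[[t]]$. Thus relations between cycles over $K$ specialize to every smooth $\alpha$ \cite[\S20.3]{Fu}.

\begin{proof}[Proof of Theorem \ref{th_X}]
By Proposition \ref{prop_curves} and Theorem \ref{th_DV}, there is a generic complex form $\alpha$ and a morphism $f:\Sigma\to F$ from an elliptic surface such that $f^*\sigma_F\neq0$, where $\sigma_F$ is the symplectic form. After spreading out and specializing, we may assume that $f$ is defined over $\overline K$. Let $S\subset F_K$ be its image, an integral surface over $K$. The variety $U\times_FU\times_FS$ is smooth over $S$ and has dimension $20$. We put
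$$
\gamma=(q,q)_*[U\times_FU\times_FS]\in\CH_{20}(X_K\times X_K).
$$
This is the composition of $U^t$, of the multiplication by $[S]$, and of $U$.

By Lemma \ref{l_XX} we have $\gamma=c\Delta_X+\gamma_0$, where $\gamma_0$ comes from $Gr(3,V_{10})^2$. Choose $\eta\in H^{11,9}(X)$ with $p_*q^*\eta=\sigma_F$. The cycle $\gamma_0$ acts as zero on $\eta$, so
$$
c\int_X\eta\wedge\overline\eta=\int_{S_\C}\sigma_F\wedge\overline\sigma_F>0.
$$
Hence $c\neq0$.

Now we specialize to a given smooth form. Let $\mathcal S$ be the closure of $S$ in the family of fourfolds over $\C[[t]]$, and let $\sum n_iS_i$ be the cycle of its special fiber. The geometric generic fiber of $\mathcal S$ is covered by the images of stable maps of genus one and of a fixed positive degree. The space of such stable maps to $\mathcal S$ is proper, so the special fiber is covered by them as well. Therefore each $S_i$ is covered by curves of bounded degree and of geometric genus at most one.

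It follows that $S_i$ is dominated by an elliptic or a ruled surface. A ruled surface is itself dominated by the product of a curve and an elliptic curve. So there is an elliptic surface $\Sigma_i$ and a morphism $f_i:\Sigma_i\to S_i$ of some degree $d_i>0$. The multiplication by $[S_i]$ is $d_i^{-1}f_{i*}\circ f_i^*$. The specialization of $\gamma=c\Delta_X+\gamma_0$ is the required relation, with $m_i=n_i/(cd_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_quadratic}]
It is enough to work over $K$. Lemma \ref{l_FF} gives the relation with some $a\in\Q$, and we have to show that $a\neq0$.

By Theorem \ref{th_DV}, the K\"unneth component of $[I]$ in $H^{2,0}(F)\otimes H^{0,2}(F)$ is a nonzero multiple of $\sigma_F\otimes\overline\sigma_F$. Its square is the component of $[I]^2$ in $H^{4,0}(F)\otimes H^{0,4}(F)$, which is therefore nonzero. The corresponding component of $[\Gamma_1]$ is zero, because $H^{i,j}(X)=0$ for $|i-j|>2$. Hence $a\neq0$.
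\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
The cycle $\Gamma_0$ is a sum of exterior products, so it factors through a point. Hence the first assertion of (\ref{main_1}) follows from Theorem \ref{th_X}. If $j:F\to F\times F$ is the diagonal embedding, then
$$
I^2=j^*\circ(U^t\times U^t)\circ(U\times U)\circ j_*.
$$
By Theorem \ref{th_quadratic} the diagonal of $F$ thus factors through $X\times X$. This gives the second assertion.

We prove (\ref{main_2}). Decompose each $\h(\Sigma_i)$ into its even and odd parts as in \cite{Mu}. The identity of $\h(X)$ is then a sum $u+v$, where $u$ factors through twists of the even parts and $v=v_2\circ v_1$ factors through a sum $M$ of twists of the odd parts. As $X$ has no odd cohomology, the endomorphism $v_1\circ v_2$ of $M$ is homologically trivial. The motive $M$ is a summand of a sum of twists of motives of curves, so $v_1\circ v_2$ is nilpotent \cite{Ki}. Hence $v$ is nilpotent and $u$ is invertible.

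The Chow group of the even part of $\h(\Sigma_i)$ is the sum of the Albanese kernel of $\Sigma_i$ and a finite-dimensional space \cite{Mu}. It is $\wedge$-finite by Proposition \ref{prop_surface} and Lemma \ref{l_formal}. Since $u$ is invertible, $\CH(X)$ is a finite sum of images of these groups under correspondences. So it is $\wedge$-finite.

For a point $[W]\in F$, Theorem \ref{th_quadratic} gives
$$
a[W]=j^*(U^t\times U^t)_*\big(U_*[W]\times U_*[W]\big)-\Gamma_{1*}[W].
$$
Therefore $\CH_0(F)$ is contained in a finite sum of images of $\CH(X)$ and of the span of $\CH(X)\times\CH(X)$. It is $\wedge$-finite by Lemma \ref{l_formal}.

Finally, take an $N$ which works for one generic complex form. It works for all of them, since they are conjugate under $\mathrm{Aut}(\C)$. The tuples $(\alpha,W_1,\ldots,W_N)$ with $\alpha$ smooth and $[W_i]\in F$ form an irreducible variety. The locus where $[W_1]\wedge\ldots\wedge[W_N]=0$ is a countable union of closed subsets. It contains the very general point, so it is the whole variety.
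\end{proof}

\subsection{Technical lemmas: elliptic curves}

Here we prove the following statement.

\begin{proposition}
\label{prop_curves}
For every $Y$ in a non-empty Euclidean open subset of $\mathcal M$ there is an elliptic surface $\Sigma$ and a morphism $f:\Sigma\to Y$ with $f^*\sigma_Y\neq0$.
\end{proposition}

On a smooth quadric $\{Q=0\}\subset\P^3$ take general curves $R_1$ and $R_2$ of bidegrees $(2,1)$ and $(1,2)$. They are smooth and rational, and they meet transversally at five points $p_1,\ldots,p_5$. Their union is cut out on the quadric by a cubic $G$. For a general quadratic form $Q'$ and a general linear form $L$, the quartic
$$
S=\{QQ'+GL=0\}
$$
is smooth. Indeed, by Bertini's theorem it suffices to check this on $R_1\cup R_2$, and there $Q'dQ+LdG$ does not vanish. On the K3 surface $S$ we have $(R_1+R_2)^2=6$.

The form $\sigma_S$ identifies the tangent space to $|R_1+R_2|=\P^4$ at $R_1\cup R_2$ with the space of sections of the dualizing sheaf of this curve. Such a section is determined by its residues $r_1,\ldots,r_5$ on $R_1$, which are subject only to $\sum r_i=0$. The differential of the smoothing parameter of the node $p_i$ is a nonzero multiple of $r_i$.

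Let $\mathcal D\subset|R_1+R_2|$ be the germ of the locus where the nodes $p_4$ and $p_5$ persist. It is a smooth surface. Normalizing these two nodes, we get a family of unramified maps $\phi_b:C_b\to S$, $b\in\mathcal D$, from stable curves of genus two. The central curve $C_0$ consists of $R_1$ and $R_2$ glued at $p_1,p_2,p_3$. The space of first order deformations of $\phi_b$ is
$$
T_b\mathcal D=H^0(C_b,N_{\phi_b})=H^0(C_b,\omega_{C_b}).
$$
The group $\mathfrak S_3$ acts on $C_0$, permuting the nodes and preserving each component.

\begin{lemma}
\label{l_bielliptic}
There is a transposition $\iota\in\mathfrak S_3$ with the following properties. The subspace $B\subset\mathcal D$ over which $\iota$ extends is a smooth curve. For small $b\in B\smallsetminus\{0\}$ the curve $C_b$ is smooth, the quotient $E_b=C_b/\iota$ has genus one, and a generator $\omega_b\in H^0(\omega_{C_b})$ of $T_bB$ satisfies $\omega_b+\iota^*\omega_b\neq0$.
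\end{lemma}

\begin{proof}
The Kuranishi space of $C_0$ has tangent space $\bigoplus_{i=1}^3T_{p_i}R_1\otimes T_{p_i}R_2$. The transposition fixing $p_i$ acts by $-1$ on both factors of the $i$-th summand, hence trivially on that summand. So we can choose smoothing parameters $t_1,t_2,t_3$ of the nodes which are permuted by $\mathfrak S_3$. They are coordinates on the Kuranishi space.

The plane $T_0\mathcal D$ maps isomorphically onto a plane $c_1t_1+c_2t_2+c_3t_3=0$ with all $c_i\neq0$. The three sums $c_i+c_j$, $i\neq j$, cannot all vanish. Suppose that $c_1+c_2\neq0$, and take $\iota=(12)$. This involution extends exactly over $\{t_1=t_2\}$. Hence $B$ is a smooth curve, with tangent vector
$$
\big(1,\,1,\,-(c_1+c_2)/c_3\big)
$$
at the origin. All three coordinates are nonzero, so $C_b$ is smooth for $b\neq0$.

On $H^0(\omega_{C_0})$ the involution exchanges $r_1$ and $r_2$ and preserves $r_3$. Its invariant subspace is a line, so $E_b$ has genus one. An anti-invariant section has $r_3=0$, whereas $r_3(\omega_0)\neq0$. Thus $\omega_0+\iota^*\omega_0\neq0$, and the same holds for small $b$.
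\end{proof}

Every orbit of $\iota$ on $C_0$ lies in one component, and $\phi_0$ embeds each component. As $\phi_0$ is unramified, the map $C_0\to(C_0/\iota)\times S$ is a closed embedding. So $C_b\to E_b\times S$ is a closed embedding for small $b\in B$. For $b\neq0$ it is a flat family of subschemes of length two, which defines a morphism
$$
g_b:E_b\to S^{[2]}.
$$
Write $H^2(S^{[2]},\mathbb Z)=H^2(S,\mathbb Z)\oplus\mathbb Z\delta$, where $2\delta$ is the exceptional divisor and $\delta^2=-2$. A class $x\in H^2(S,\mathbb Z)$ has degree $x\cdot(R_1+R_2)$ on $E_b$. The class $\delta$ has degree $1$, because $C_b\to E_b$ has two branch points. Therefore $g_{b*}[E_b]$ is dual, for the Beauville--Bogomolov form, to $h/2$, where
$$
h=2(R_1+R_2)-\delta.
$$
The class $h$ is primitive, of square $22$ and divisibility $2$.

\begin{proof}[Proof of Proposition \ref{prop_curves}]
Fix a small $b\neq0$. A first order deformation of the pair $(E_b,g_b)$ gives a first order deformation of the triple $(C_b,\iota,\phi_b)$, and is determined by it. So these deformations form the line $T_bB$.

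Let $Y_t$, $t\in\Def$, be the Kuranishi family of $S^{[2]}$. The base is smooth of dimension $21$. Let $\Def_h$ be the smooth hypersurface where $h$ is of type $(1,1)$. Choose an origin on $E_b$, and let $\mathcal H$ be the germ parametrizing a point $t\in\Def$, a deformation $E$ of the pointed curve $E_b$, and a map $E\to Y_t$ deforming $g_b$. The pairs $(t,E)$ depend on $22$ parameters. Relative to them, the tangent and obstruction spaces of $\mathcal H$ are $H^0$ and $H^1$ of $g_b^*T_{S^{[2]}}$. Thus
$$
\dim\mathcal H\geq22+\chi(E_b,g_b^*T_{S^{[2]}})=22.
$$

The fiber of $\mathcal H$ over $0\in\Def$ has a two-dimensional tangent space, given by $T_bB$ and by the position of the origin. So $\mathcal H$ embeds in $\Def\times\C^2$ over $\Def$. The class of a curve is a Hodge class, so the reduced space $\mathcal H_{\rm red}$ lies in $\Def_h\times\C^2$. This germ is smooth of dimension $22$, and we conclude that $\mathcal H_{\rm red}=\Def_h\times\C^2$.

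For each small $t\in\Def_h$ we now have a family of genus one curves mapping to $Y_t$, with base $\{t\}\times\C^2$. Contracting $\sigma_{Y_t}$ with a tangent vector to the base gives a $1$-form on the curve. For $t=0$ and the direction of $B$, the pull-back of this $1$-form to $C_b$ is $\omega_b+\iota^*\omega_b\neq0$. Hence the contraction is not identically zero for any small $t$.

For very general $t\in\Def_h$ the Picard group of $Y_t$ is generated by $h$, which has positive square and positive degree on a curve. So $h$ is ample on $Y_t$ for $t$ in a non-empty open subset of $\Def_h$ (see \cite{De}), and this subset has open image in $\mathcal M$. For such $t$ our family lies in an irreducible algebraic family of maps from genus one curves to $Y_t$. Restrict the latter to a general curve in its base. A suitable smooth projective model of the total space is the required surface $\Sigma$.
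\end{proof}

\subsection{Technical lemmas: the generic fiber}

We will use the following remark. If $\mathcal V\subset\Omega\times\Lambda^3V_{10}^*$ is a vector subbundle over a variety $\Omega$, all defined over $\Q$, then $\CH(\Omega)$ surjects onto the Chow group of the generic fiber of $\mathcal V\to\Lambda^3V_{10}^*$. This follows from homotopy invariance and the localization sequence.

\begin{lemma}
\label{l_XX}
The group $\CH_{20}(X_K\times X_K)$ is spanned by $\Delta_X$ and by restrictions of cycles on $Gr(3,V_{10})^2$.
\end{lemma}

\begin{proof}
Two distinct points of $Gr(3,V_{10})$ impose independent linear conditions on $\alpha$. Apply the remark to the complement of the diagonal in $Gr(3,V_{10})^2$, and then use the localization sequence.
\end{proof}

Let $X_4\subset Gr(4,V_{10})$ be the variety of $4$-dimensional subspaces on which the generic form vanishes. It is smooth of dimension $20$, being the zero locus of a generic section of a globally generated bundle of rank $4$.

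\begin{lemma}
\label{l_X4}
Over $K$, the motive $\h(X_4)$ is a direct summand of a sum of Tate twists of $\h(X)$.
\end{lemma}

\begin{proof}
The variety $P=\{V_3\subset V_4:\alpha|_{V_3}=0\}$ is a $\P^6$-bundle over $X$. Over a point $[V_4]\in X_4$ its fiber is the whole space $\P^3$ of hyperplanes of $V_4$. Let $\pi:P'\to X_4$ be this $\P^3$-bundle and $i:P'\to P$ the inclusion. In the flag variety, $P'$ is cut out by a section of $\Lambda^3V_4^*$, and $P$ by its image in $\Lambda^3V_3^*$. So the normal bundle of $i$ is the kernel of $\Lambda^3V_4^*\to\Lambda^3V_3^*$. On a fiber of $\pi$ it is $\Omega_{\P^3}(1)$, whose third Chern class has degree $-1$. The self-intersection formula gives the equality of correspondences $\pi_*\circ i^*\circ i_*\circ\pi^*=-\Delta_{X_4}$. We conclude by the projective bundle formula for $P\to X$.
\end{proof}

\begin{lemma}
\label{l_FF}
Every class in $\CH^4(F_K\times F_K)$ is the sum of a multiple of $\Delta_F$ and a correspondence which factors through $X$.
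\end{lemma}

\begin{proof}
For $2\leq k\leq6$ let $\Omega_k\subset Gr(6,V_{10})^2$ be the set of pairs $(W,W')$ with $\dim(W\cap W')=k$. It is irreducible of codimension $k(k-2)$. Since $\Lambda^3W\cap\Lambda^3W'=\Lambda^3(W\cap W')$, such a pair imposes $40-\binom k3$ linear conditions on $\alpha$. Therefore the intersection $I_k$ of $\Omega_k$ with $F_K\times F_K$ is empty or irreducible of dimension $8-k(k-2)+\binom k3$. For $k=2,3,4,5,6$ these dimensions are
$$
8,\quad6,\quad4,\quad3,\quad4.
$$
By the remark, $\CH(\Omega_k)$ surjects onto $\CH(I_k)$. We remove the strata one at a time.

On $I_2$ every class is restricted from $Gr(6,V_{10})^2$. Such restrictions factor through a point. So we may assume that our class is supported on $I_3\cup\ldots\cup I_6$.

The variety $\Omega_3$ is open in a tower of Grassmann bundles over $Gr(3,V_{10})$. Hence $\CH(I_3)$ is spanned by products $\mu\mu'\mu''$ of monomials in the Chern classes of $W$, $W'$ and $W\cap W'$. The refined intersection class $(q,q)^!\Delta_X$ is a $6$-cycle on $U\times_XU$. This scheme lies over $I_3\cup\ldots\cup I_6$, and over $I_3$ it maps bijectively. So the intersection is proper there, and the class gives a positive multiple of $[I_3]$. It follows that the correspondence
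$$
\mu'\circ U^t\circ\mu''\circ U\circ\mu,
$$
where the monomials act by multiplication, is represented by a class on $I_3\cup\ldots\cup I_6$ whose restriction to $I_3$ is a positive multiple of $\mu\mu'\mu''$. These correspondences factor through $X$. After subtracting them we may assume that our class is supported on $I_4\cup I_5\cup I_6$. It is then a combination of $[\overline{I_4}]$ and $\Delta_F$.

Let $U_4\subset F\times X_4$ be the variety of pairs $V_4\subset W$. It has dimension $12$. As above, $U_4^t\circ U_4$ is represented by a $4$-cycle on $I_4\cup I_5\cup I_6$ and the intersection is proper over $I_4$. Thus
$$
U_4^t\circ U_4=m[\overline{I_4}]+m'\Delta_F,\qquad m>0.
$$
The left hand side factors through $X$ by Lemma \ref{l_X4}, which finishes the proof.
\end{proof}

\subsection{Technical lemmas: alternating products}

\begin{lemma}
\label{l_formal}
Finite-dimensional spaces of cycles are $\wedge$-finite. Finite sums of $\wedge$-finite spaces, and their images under correspondences, are $\wedge$-finite. If $G\subset\CH(Y)$ and $G'\subset\CH(Y')$ are $\wedge$-finite, so is the span of $G\times G'$ in $\CH(Y\times Y')$.
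\end{lemma}

\begin{proof}
The first two sentences follow from multilinearity and the pigeonhole principle. Suppose that $N_0$ works for $G$ and $G'$. For a partition $\mu$ of $N$ with at least $N_0$ rows, the central idempotent $e_\mu\in\Q[\mathfrak S_N]$ belongs to the two-sided ideal generated by the antisymmetrizer of $N_0$ letters. So it kills all exterior products of $N$ elements of $G$, and likewise for $G'$. The sign representation occurs in the tensor product of two irreducible representations only if their partitions are transposed. If $N>(N_0-1)^2$, one of two transposed partitions has at least $N_0$ rows. Hence such an $N$ works for $G\times G'$.
\end{proof}

The rest of the subsection is the proof of the following proposition.

\begin{proposition}
\label{prop_surface}
The Albanese kernel of an elliptic surface is $\wedge$-finite.
\end{proposition}

We realize elliptic curves inside a Clifford algebra, so that their points can be multiplied. Let $R=\C[x_0,x_1]$, let $R_k$ be the space of forms of degree $k$, and put
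$$
l_1=-x_1,\qquad l_2=x_1-x_0,\qquad l_3=x_0.
$$
Let $A$ be the $R$-algebra generated by $e_1,e_2,e_3$ with $e_i^2=l_i$ and $e_ie_j=-e_je_i$ for $i\neq j$. It is free over $R$. We grade it by $\deg e_i=1$ and $\deg x_i=2$. The element $\epsilon=e_1+e_2+e_3$ satisfies $\epsilon^2=0$.

Let $g\mapsto g^*$ be the $R$-linear anti-involution which fixes the $e_i$. For $g\in A_N$ the norm $\nu(g)=gg^*$ belongs to $R_N$, and it is multiplicative. For $\lambda\in\C\smallsetminus\{0,1\}$, the fiber of $A$ at $(x_0,x_1)=(1,\lambda)$ is the Clifford algebra of a non-degenerate ternary form. A spin representation identifies both its even part and its odd part with the space of $2\times2$ matrices. Then $A_1$ becomes the space of traceless matrices and $\nu$ becomes the determinant up to sign. We write $g(\lambda)$ for the matrix of a homogeneous element $g$.

In the coordinates $w=\sum y_ie_i$ on $A_1$, put
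$$
E_\lambda=\{w:w^2=x_1-\lambda x_0\}=\{y_2^2-y_1^2=1,\ y_2^2-y_3^2=\lambda\}.
$$
For $\lambda\neq0,1$ the closure $\overline E_\lambda\subset\P^3$ is a smooth curve of genus one. The involution $w\mapsto-w$ fixes the four points at infinity. We take one of them as the origin, so that this involution is the inversion. At $\lambda=0$ the curve degenerates to two conics meeting at two points. In particular its $j$-invariant has a pole there and is not constant.

\begin{lemma}
\label{l_factor}
Let $\lambda_1,\ldots,\lambda_N\in\C\smallsetminus\{0,1\}$ be distinct, and let $g\in A_N$ satisfy $\nu(g)=\prod(x_1-\lambda_ix_0)$. A factorization $g=w_1\cdots w_N$ with $w_i\in E_{\lambda_i}$ is unique up to an even number of sign changes. Its existence is an open condition on $(g,\lambda_1,\ldots,\lambda_N)$.
\end{lemma}

\begin{proof}
Put $l=x_1-\lambda_1x_0$. Since $l$ is a simple factor of $\nu(g)$, the matrix $g(\lambda_1)$ has rank one. The traceless matrices which kill its image form a line, and they are nilpotent. So the elements $w\in A_1$ with $wg\in lA$ form a line, and on it $w^2\in\C l$.

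If $g=w_1g'$ with $w_1^2=l$, then $w_1$ lies on this line and is determined up to sign. Conversely, if $w^2$ is not identically zero on the line, which is an open condition, we can normalize $w^2=l$. Then $wg=lg'$ gives $g=wg'$. We conclude by induction on $N$.
\end{proof}

The next lemma describes what happens when two factors are exchanged. For $w\in E_\lambda$ we put $z(w)=[w]-[-w]\in\CH_0(\overline E_\lambda)$.

\begin{lemma}
\label{l_exchange}
Let $\lambda\neq\mu$ belong to $\C\smallsetminus\{0,1\}$. There is a birational involution $(w_1,w_2)\mapsto(w_1',w_2')$ of $(E_\lambda\times E_\mu)/\pm1$, depending algebraically on $(\lambda,\mu)$, such that
$$
w_1w_2=-w_2'w_1'\qquad\mbox{and}\qquad z(w_1')\times z(w_2')=z(w_1)\times z(w_2),
$$
the second equality being in $\CH_0(\overline E_\lambda\times\overline E_\mu)$.
\end{lemma}

\begin{proof}
The forms $w_1^2$ and $w_2^2$ are a basis of $R_1$, so
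$$
w_1w_2+w_2w_1=uw_1^2+vw_2^2
$$
for some $u,v\in\C$. Expanding the products, we get
$$
(w_1-vw_2)^2=(1-uv)w_1^2,\qquad(w_2-uw_1)^2=(1-uv)w_2^2,
$$
$$
(w_2-uw_1)(w_1-vw_2)=-(1-uv)w_1w_2.
$$
Only four lines in $A_1$ consist of elements of square zero, and for a general pair the plane $\langle w_1,w_2\rangle$ contains none of them. Thus $uv\neq1$. We choose $\rho$ with $\rho^2=1-uv$ and put
$$
w_1'=(w_1-vw_2)/\rho,\qquad w_2'=(w_2-uw_1)/\rho.
$$
This defines a rational self-map $\psi$ of $(E_\lambda\times E_\mu)/\pm1$ with $w_1w_2=-w_2'w_1'$. Applying $*$, we find $w_1'w_2'=-w_2w_1$. By Lemma \ref{l_factor} the map $\psi$ is an involution. It extends to an automorphism of the Kummer surface of $\overline E_\lambda\times\overline E_\mu$.

We claim that $\psi$ is symplectic. An anti-symplectic involution of a K3 surface has no isolated fixed points, so it suffices to find one. Where the formula is defined, the fixed points are given by $u=v=0$. If $y_i$ and $\tilde y_i$ are the coordinates of $w_1$ and $w_2$, this means that $y_i\tilde y_i$ is a number $\kappa$ independent of $i$. For $\kappa\neq0$ the equations of $E_\mu$ become
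$$
\kappa^2=-y_1^2y_2^2,\qquad\lambda y_1^2=\mu y_3^2.
$$
Together with the equations of $E_\lambda$ they give
$$
(y_1^2,\,y_2^2,\,y_3^2)=\frac1{\lambda-\mu}\big(\mu(1-\lambda),\ \lambda(1-\mu),\ \lambda(1-\lambda)\big).
$$
This is a finite non-empty set of solutions, which proves the claim.

A symplectic involution of a projective K3 surface acts trivially on $\CH_0$ \cite{V12}. Hence $\psi$ preserves the class $[(w_1,w_2)]+[(-w_1,-w_2)]$. Since $\psi$ commutes with $(w_1,w_2)\mapsto(w_1,-w_2)$, it also preserves $[(w_1,-w_2)]+[(-w_1,w_2)]$. The difference of these two classes is $z(w_1)\times z(w_2)$.
\end{proof}

We call a product $g=w_1\cdots w_N$ as in Lemma \ref{l_factor} \emph{good} if its factors can be put in any order by successive exchanges given by the formulas of Lemma \ref{l_exchange}. This is an open condition, and a general product is good.

\begin{lemma}
\label{l_linear}
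Let $N\geq3$ be odd and let $g\in A_N$ be good. The map
$$
A_{N-1}\to R_N,\qquad h\mapsto\nu(g+h\epsilon)-\nu(g)
$$
is linear, and its image has codimension at most two.
\end{lemma}

\begin{proof}
Put $N=2m-1$. Write
$$
g\epsilon=a+b_1e_2e_3+b_2e_3e_1+b_3e_1e_2,
$$
with $a\in R_m$ and $b_i\in R_{m-1}$. Write $h$ in the same way, with coefficients $a'\in R_{m-1}$ and $b_i'\in R_{m-2}$. Since $\epsilon^2=0$, our map sends $h$ to
$$
(g\epsilon)h^*+h(g\epsilon)^*=2\,(aa'+l_2l_3b_1b_1'+l_3l_1b_2b_2'+l_1l_2b_3b_3').
$$
So it is linear, and its image is the part of degree $N$ of the ideal
$$
J=(a,\ l_2l_3b_1,\ l_3l_1b_2,\ l_1l_2b_3).
$$

We check that $J$ has no zeros on $\P^1$. A point $\lambda\neq0,1,\infty$ is a zero of $J$ only if $(g\epsilon)(\lambda)=0$. If $\lambda$ is not one of the $\lambda_i$, this is impossible because $g(\lambda)$ is invertible. If $\lambda=\lambda_i$, we reorder the factors and write $g=g'w$ with $w\in E_\lambda$ and $g'(\lambda)$ invertible. The matrices $w(\lambda)$ and $\epsilon(\lambda)$ are nilpotent and not proportional, so their product is nonzero.

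At the zero of $l_1$, the quotient of the fiber of $A$ by $e_1$ is the Clifford algebra of a non-degenerate binary form. There $g$ is invertible and $\epsilon\neq0$, so $a+b_1e_2e_3\neq0$. Thus this point is not a zero of $J$. The zeros of $l_2$ and $l_3$ are treated in the same way.

Consequently $J$ contains two coprime forms of degree $m+1$. The quotient of $R$ by two such forms has dimension two in degree $2m-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_surface}]
The Albanese kernel is a birational invariant, and a generically finite surjective morphism induces a surjection on it. So we may make a finite base change. In the isotrivial case we are reduced to a product of curves $C\times E$. Its Albanese kernel is a Chow group of $\h^1(C)\otimes\h^1(E)$, and some exterior power of this motive vanishes \cite{Ki}.

In the remaining case we may assume that $\pi:\Sigma\to C$ is the relatively minimal model of the pull-back of the family $\overline E_\lambda$ by a morphism $\lambda:C\to\P^1$ of degree $d>0$. Fix a point $c_0$ with $\lambda(c_0)=0$. The fiber over $c_0$ is a connected union of rational curves. For $P\in\Sigma$ put $z(P)=[P]-[-P]$. Then $z(P)=0$ if $\pi(P)=c_0$.

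On a smooth fiber, $[P]+[-P]$ is twice the class of the origin. So $\CH_0(\Sigma)$ is spanned by the $z(P)$ and by the points of the zero section. It follows that the $z(P)$ span the kernel of $\pi_*$, which contains the Albanese kernel. Let $N$ be odd with
$$
N>\mathrm{genus}(C)+3d.
$$
We will prove that $z(P_1)\wedge\ldots\wedge z(P_N)=0$. By specialization we may assume that the points $P_i=(c_i,w_i)$ are general. Put
$$
D=c_1+\ldots+c_N,\qquad g=w_1\cdots w_N.
$$
The product $g$ is good.

\emph{The alternating product depends only on $(D,g)$.} Indeed, it is not affected by an even number of sign changes. An exchange replaces two adjacent points $(c_i,w_i)$, $(c_{i+1},w_{i+1})$ by $(c_{i+1},-w'_{i+1})$, $(c_i,w'_i)$. The sign of the transposition cancels the minus sign, so the alternating product is unchanged by Lemma \ref{l_exchange}. By Lemma \ref{l_factor} these operations give all the $M=2^{N-1}N!$ factorizations of $g$ attached to the orderings of $D$. The same holds for every good product.

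\emph{The pair $(D,g)$ moves in a rational curve.} The norm along $\lambda$ is a homogeneous polynomial map of degree $d$
$$
\Nm:H^0(C,\mathcal O_C(D))\to R_N,\qquad\mathrm{div}\,\Nm(s)=\lambda_*\mathrm{div}(s).
$$
Choose a section $s$ with divisor $D$ and $\Nm(s)=\nu(g)$. Let $H\subset R_N$ consist of the forms which lie in the image of the map of Lemma \ref{l_linear} and do not involve $x_1^N$. It has codimension at most three. For $s'$ in a fixed complement of $\C s$, write
$$
\Nm(s+ts')=\nu(g)+\sum_{k=1}^dt^k\,n_k(s').
$$
The conditions $n_k(s')\in H$ are at most $3d$ homogeneous equations of positive degree. The complement has dimension at least $N-\mathrm{genus}(C)>3d$, so there is a solution $s'\neq0$. Choose $h_k\in A_{N-1}$ mapping to $n_k(s')$, and put
$$
D_t=\mathrm{div}(s+ts'),\qquad g_t=g+\sum_{k=1}^dt^kh_k\epsilon.
$$
Then $\nu(g_t)=\Nm(s+ts')$ for all $t\in\C$. This form has divisor $\lambda_*D_t$, and its coefficient of $x_1^N$ is $1$. By Lemma \ref{l_factor}, $g_t$ is a good product for $t$ in a Zariski neighborhood of $0$.

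\emph{Conclusion.} The orderings of $D_t$, together with the corresponding factorizations of $g_t$, form an \'etale cover of degree $M$ of this neighborhood. Let $T\to\P^1$ be its smooth completion, which may be disconnected. The factors define a morphism $(P_1,\ldots,P_N):T\to\Sigma^N$. The equality $\sum\pi(P_i)=D_t$ holds on a dense subset of $T$, hence everywhere. Consider the class
$$
\sum_{\tau\in T_t}z(P_1(\tau))\wedge\ldots\wedge z(P_N(\tau))\in\CH_0(\Sigma^N),
$$
where the points of the fiber $T_t$ are counted with multiplicities. It is the image of $[t]$ under a correspondence, so it does not depend on $t\in\P^1$.

For $t=0$ it is $M$ times our alternating product. On the other hand, some member $D_{t_0}$ of the pencil contains $c_0$. At each point of $T$ over $t_0$, one of the $P_i$ lies over $c_0$, and then $z(P_i)=0$. So the class vanishes for $t=t_0$, and the proposition follows.
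\end{proof}

\begin{thebibliography}{99}

\bibitem{ABS}
V.~Adler, A.~Bobenko and Yu.~Suris.
\newblock Geometry of Yang--Baxter maps: pencils of conics and quadrirational mappings.
\newblock {\em Comm. Anal. Geom.}, 12, 2004.

\bibitem{Ak}
R.~Akazawa.
\newblock Ambient Chow rings of Debarre--Voisin fourfolds and the Beauville--Voisin conjecture.
\newblock arXiv:2610.23376, 2026.

\bibitem{Ba}
I.~Bazhov.
\newblock On the variety of triangles for a hyper-K\"ahler fourfold constructed by Debarre and Voisin.
\newblock arXiv:1801.06795, 2018.

\bibitem{BV}
A.~Beauville and C.~Voisin.
\newblock On the Chow ring of a K3 surface.
\newblock {\em J. Algebraic Geom.}, 13, 2004.

\bibitem{BFM}
M.~Bernardara, E.~Fatighenti and L.~Manivel.
\newblock Nested varieties of K3 type.
\newblock {\em J. \'Ec. polytech. Math.}, 8, 2021.

\bibitem{CMP}
F.~Charles, G.~Mongardi and G.~Pacienza.
\newblock Families of rational curves on holomorphic symplectic varieties and applications to 0-cycles.
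\newblock {\em Compos. Math.}, 160, 2024.

\bibitem{De}
O.~Debarre.
\newblock Hyper-K\"ahler manifolds.
\newblock {\em Milan J. Math.}, 90, 2022.

\bibitem{DV}
O.~Debarre and C.~Voisin.
\newblock Hyper-K\"ahler fourfolds and Grassmann geometry.
\newblock {\em J. reine angew. Math.}, 649, 2010.

\bibitem{FKP}
F.~Flamini, A.~L. Knutsen and G.~Pacienza.
\newblock On families of rational curves in the Hilbert square of a surface.
\newblock {\em Michigan Math. J.}, 58, 2009.

\bibitem{FLV}
L.~Fu, R.~Laterveer and C.~Vial.
\newblock The generalized Franchetta conjecture for some hyper-K\"ahler varieties.
\newblock {\em J. Math. Pures Appl.}, 130, 2019.

\bibitem{Fu}
W.~Fulton.
\newblock {\em Intersection Theory}.
\newblock Springer, second edition, 1998.

\bibitem{Ki}
S.-I. Kimura.
\newblock Chow groups are finite dimensional, in some sense.
\newblock {\em Math. Ann.}, 331, 2005.

\bibitem{La}
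R.~Laterveer.
\newblock A remark on the motive of the Fano variety of lines of a cubic.
\newblock {\em Ann. Math. Qu\'e.}, 41, 2017.

\bibitem{MM}
S.~Mori and S.~Mukai.
\newblock The uniruledness of the moduli space of curves of genus 11.
\newblock In {\em Algebraic Geometry (Tokyo/Kyoto, 1982)}, Lecture Notes in Math. 1016. Springer, 1983.

\bibitem{Mu}
J.~P. Murre.
\newblock On the motive of an algebraic surface.
\newblock {\em J. reine angew. Math.}, 409, 1990.

\bibitem{NO}
D.~Nesterov and G.~Oberdieck.
\newblock Elliptic curves in hyper-K\"ahler varieties.
\newblock {\em Int. Math. Res. Not.}, 2021.

\bibitem{Ra}
Z.~Ran.
\newblock Hodge theory and deformations of maps.
\newblock {\em Compositio Math.}, 97, 1995.

\bibitem{Ro}
A.~A. Roitman.
\newblock Rational equivalence of zero-cycles.
\newblock {\em Math. USSR Sb.}, 18, 1972.

\bibitem{V96}
C.~Voisin.
\newblock Remarks on zero-cycles of self-products of varieties.
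\newblock In {\em Moduli of Vector Bundles}, Lecture Notes in Pure and Appl. Math. 179. Dekker, 1996.

\bibitem{V08}
C.~Voisin.
\newblock On the Chow ring of certain algebraic hyper-K\"ahler manifolds.
\newblock {\em Pure Appl. Math. Q.}, 4, 2008.

\bibitem{V12}
C.~Voisin.
\newblock Symplectic involutions of K3 surfaces act trivially on $\CH_0$.
\newblock {\em Doc. Math.}, 17, 2012.

\bibitem{V13}
C.~Voisin.
\newblock The generalized Hodge and Bloch conjectures are equivalent for general complete intersections.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 46, 2013.

\bibitem{V18}
C.~Voisin.
\newblock Triangle varieties and surface decomposition of hyper-K\"ahler manifolds.
\newblock arXiv:1810.11848, 2018.

\end{thebibliography}

\end{document}
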